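\documentclass{article}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\df}{{\rm def}}
\newcommand{\Ver}{{\rm Ver}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The $p$-adic monodromy of complete intersections\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
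\maketitle

\begin{abstract}
We study the smooth complete intersections $X$ of a given dimension $m$ and multidegree, in characteristic $p$, whose Hasse--Witt matrix is invertible. For these, $H^m_{\text{\rm\'et}}(X,\ZZ_p)$ is free of rank $N$, the geometric genus. We prove that its geometric monodromy group is $\GL_N(\ZZ_p)$, unless $p=2$ and the canonical bundle is an even power of $\cO_X(1)$. In that case the group is the full stabiliser of a non-zero linear form modulo $2$. This extends Igusa's theorem on plane cubics to all dimensions, multidegrees and primes. As an application we find the limiting distribution, over large finite fields of characteristic $p$, of the $p$-part of the class group of a plane curve or any other complete intersection curve.
\end{abstract}

\section{Introduction}\label{sec:intro}

Statistical questions about $p$-torsion on varieties over finite fields of characteristic $p$, such as those in \cite{CEZB}, lead to the problem of computing $p$-adic monodromy groups. We solve this problem for complete intersections. Fix a prime $p$, an algebraic closure $k$ of $\FF_p$, and integers $m,r\geq1$ and $d_1,\dots,d_r\geq2$. Put
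\[
n=m+r,\qquad D=d_1+\dots+d_r .
\]
Let $f=(f_1,\dots,f_r)$ be a tuple of forms of degrees $d_1,\dots,d_r$ in $x_0,\dots,x_n$ whose zero scheme $X_f=Z(f)\subset\PP^n$ has dimension $m$. The dimension $N$ of $H^m(X_f,\cO)$ is that of the degree $D-n-1$ part of $k[x_0,\dots,x_n]/(f)$, and does not depend on $f$. For a hypersurface, $N=\binom{D-1}{n}$. We assume throughout that $D\geq n+1$, since otherwise $N=0$.

\begin{definition}\label{def:main}{\rm
The \emph{defect} $\df(X)$ of a complete intersection $X$ is the dimension of the largest subspace of $H^{\dim X}(X,\cO_X)$ on which Frobenius is nilpotent, with $\df(\emptyset)=0$. We call $X$ \emph{ordinary} if $\df(X)=0$, that is, if its Hasse--Witt matrix is invertible.

Let $U$ be the open set of tuples $f$ for which $X_f$ is smooth of dimension $m$ and ordinary. The \'etale cohomology groups $H^m(X_f,\ZZ_p)$ form a local system on $U$, with fibre $H\cong\ZZ_p^N$. The \emph{$p$-adic monodromy group} $G$ is the image of $\pi_1(U_k)$ in $\GL(H)$.
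}\end{definition}

The set $U$ is non-empty by work of Koblitz \cite{Ko} and Illusie \cite{Il}; this also follows from Lemma~\ref{lem:defect}. Replacing $U$ by a dense open subset, for instance by using a stronger notion of ordinarity, does not change $G$.

The $\ell$-adic monodromy of such families, for $\ell\neq p$, was studied by Deligne \cite{De}, and the integral monodromy over the complex numbers by Beauville \cite{Be}. Both use the Picard--Lefschetz transformations around singular fibres. These are not available for $G$, since our local system extends across every singular fibre which is ordinary.

For elliptic curves, Igusa \cite{Ig} proved that the $p$-adic monodromy group is $\ZZ_p^\times$. His theorem was extended to the moduli spaces of curves and of principally polarised abelian varieties by Ekedahl \cite{Ek} and Faltings and Chai \cite{FC}. Achter and Pries \cite{AP1,AP2} treated the $p$-rank strata of curves and of hyperelliptic curves, and there are results for Shimura varieties, see \cite{HX}. A family of complete intersections dominates one of these spaces only for a few multidegrees. For general families, D'Addezio's parabolicity theorem \cite{DA} gives information about the Zariski closure of the monodromy group, but does not determine the group itself or its reduction modulo $p$. To our knowledge $G$ has not been determined before even for plane curves of degree at least $5$.

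The obvious guess $G=\GL(H)$ is not always correct. Cais, Ellenberg and Zureick-Brown \cite[Theorem 4.2]{CEZB} discovered that the Jacobian of a general plane curve of odd degree in characteristic $2$ has a rational point of order $2$, and Castryck, Streng and Testa \cite{CST} found the same phenomenon on other toric surfaces. In short, we show that for complete intersections all such phenomena are confined to $p=2$ and are visible modulo $2$.

\begin{theorem}\label{thm:short}
For every dimension, multidegree and prime $p$, the group $G$ contains the kernel of $\GL_N(\ZZ_p)\to\GL_N(\FF_p)$. If $p$ is odd then $G=\GL_N(\ZZ_p)$.
\end{theorem}

This is a consequence of our solution to the first part of the following problem.

\begin{problem}\label{problem}
Given $p$, $m$ and $d_1,\dots,d_r$,
\begin{itemize}
\item[(i)] determine $G$;
\item[(ii)] for $m=1$, determine the distribution of the $p$-part of the group ${\rm Pic}^0(X_f)(\FF_q)$, for a random smooth $X_f$ over $\FF_q$, as $q\to\infty$ through powers of $p$.
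\end{itemize}
\end{problem}

The answers depend on a parity condition. We say that we are in the \emph{exceptional case} if $p=2$ and $D-n-1$ is even. Recall that the canonical bundle of $X_f$ is $\cO(D-n-1)$.

\begin{theorem}\label{thm:main}
Outside the exceptional case, $G=\GL(H)$. In the exceptional case there is a non-zero linear form $\lambda\colon H\to\FF_2$ such that
\[
G=\{\gamma\in\GL(H)\mid \lambda\circ\gamma=\lambda\},
\]
a subgroup of index $2^N-1$.
\end{theorem}

For a finite abelian $p$-group $\Gamma$, let $\mu_N(\Gamma)$ be the probability that the cokernel of $\gamma-1$ is isomorphic to $\Gamma$, for a Haar random $\gamma\in\GL_N(\ZZ_p)$.

\begin{theorem}\label{thm:class}
Let $m=1$, let $q$ be a power of $p$, and let $f$ be uniformly distributed among the tuples over $\FF_q$ which define a smooth curve. The probability that the $p$-part of ${\rm Pic}^0(X_f)(\FF_q)$ is isomorphic to $\Gamma$ is
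\[
\begin{cases}
\mu_N(\Gamma)+O(q^{-1/2})&\mbox{outside the exceptional case,}\\
(|\Gamma/2\Gamma|-1)\,\mu_N(\Gamma)+O(q^{-1/2})&\mbox{in the exceptional case,}
\end{cases}
\]
where the implied constant depends on $p$, $\Gamma$ and the multidegree.
\end{theorem}

\begin{remark}\label{rem:main}{\rm
(a) By Theorem~\ref{thm:main}, for each $s\geq1$ the Igusa cover of $U_k$, which parametrises bases of $H^m(X_f,\ZZ/p^s)$, is irreducible outside the exceptional case. In the exceptional case it has exactly $2^N-1$ components.

(b) Friedman and Washington \cite{FW} showed that $\mu_N(\Gamma)$ tends to the Cohen--Lenstra probability $|{\rm Aut}\,\Gamma|^{-1}\prod_{i\geq1}(1-p^{-i})$ as $N\to\infty$. Thus, if first $q$ and then the degree tend to infinity, the $p$-parts of the class groups of plane curves obey the Cohen--Lenstra law, with the extra factor $|\Gamma/2\Gamma|-1$ for odd degrees in characteristic $2$.

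(c) We make no claim about the limit in which $q$ is fixed and the degree grows. Also, our results concern $p$-adic \'etale cohomology, that is, the slope zero part of crystalline cohomology. We do not treat the other slopes.
}\end{remark}

\subsection{Proof strategy}\label{sec:strategy}

We generate $G\cap\SL(H)$ by transvections, all expressed in one fibre. The use of degenerate fibres to produce subgroups of a $p$-adic monodromy group goes back to \cite{Ek,AP1}. Our base point is a union $X_0$ of linear spaces, whose cohomology is described by the $m$-cochains of a product of simplices $\Delta$.

Suitable linear sections of $X_0$ contain triangles or quadrilaterals of lines. We deform one of these polygons into an elliptic curve, and let that curve become supersingular while everything else stays ordinary. The resulting inertia group fixes a hyperplane of $H$ pointwise. It provides a transvection for each pair of adjacent $m$-faces of $\Delta$, and elements of every determinant. It then remains to identify the group generated by these transvections. The parity condition comes from the number $D-n+1$ of $m$-faces which contain a given $(m-1)$-face.

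Section~\ref{sec:pre} contains preliminary facts, and Section~\ref{sec:base} describes the cohomology of $X_0$ and constructs $\lambda$. The inertia group is computed in Section~\ref{sec:inertia} and applied in Section~\ref{sec:trans}. The group theory is in Section~\ref{sec:gen}, and the three theorems are deduced in Section~\ref{sec:proof}.

\section{Preliminary results}\label{sec:pre}

Throughout, $\Lambda=\ZZ/p^s$ for an arbitrary $s\geq1$, cohomology with coefficients in $\Lambda$ is \'etale cohomology, and $F$ denotes Frobenius. Complete intersections may be singular or reducible. A finite one is ordinary if and only if it is reduced.

\begin{lemma}\label{lem:sheaf}
Let $\pi\colon\cX\to B$ be a flat family of complete intersections of dimension $m\geq1$ over a variety of characteristic $p$.
\begin{itemize}
\item[(i)] If the fibres are ordinary, then $R^m\pi_*\Lambda$ is a local system of free $\Lambda$-modules, of the same rank as $R^m\pi_*\cO_\cX$, and is compatible with reduction modulo smaller powers of $p$.
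\item[(ii)] Let $\cY\subseteq\cX$ be a second flat family of complete intersections of dimension $m$. Then $R^m\pi_*\Lambda_\cX\to R^m\pi_*\Lambda_\cY$ is surjective. If corresponding fibres of $\cX$ and $\cY$ have equal defects, then its kernel is a local system.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\pi_*\cO_\cX=\cO_B$, the sheaf $R^m\pi_*\cO_\cX$ is a vector bundle compatible with base change, and the other direct images vanish. On any vector bundle with a $p$-linear operator $F$, the map $F-1$ is surjective for the \'etale topology. If $F$ is bijective on the geometric fibres, then $\ker(F-1)$ is an $\FF_p$-local system of the same rank as the bundle.

By the Artin--Schreier sequence, $R^m\pi_*\FF_p$ is the kernel of $F-1$ on $R^m\pi_*\cO_\cX$, and $R^i\pi_*\FF_p=0$ for $i\neq0,m$. As the fibres are connected, the sequences
\[
0\to R^m\pi_*\ZZ/p^a\to R^m\pi_*\ZZ/p^{a+b}\to R^m\pi_*\ZZ/p^b\to0
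\]
are therefore exact. This proves (i).

In (ii), the map $R^m\pi_*\cO_\cX\to R^m\pi_*\cO_\cY$ is surjective, and its kernel is a vector bundle $\mathcal K$. By the snake lemma and the sequences above, the map with coefficients in $\Lambda$ is surjective, and its kernel is an iterated extension of copies of $\ker(F-1\mid\mathcal K)$. If the defects agree, then $F$ is bijective on the geometric fibres of $\mathcal K$.
\end{proof}

A list of non-constant forms on $\PP^n$ is in \emph{general position} if any $c\leq n$ of them define a scheme of codimension $c$, and any $n+1$ of them have no common zero.

\begin{lemma}\label{lem:defect}
Let $\cL$ be a list of forms in general position, partitioned into non-empty sublists $\cL_1,\dots,\cL_r$. Let $f_i$ be the product of the forms in $\cL_i$, and let $X=Z(f_1,\dots,f_r)$. Then
\[
\df(X)=\sum_{\cL'}\df(Z(\cL')),
\]
where $\cL'$ runs over the sublists meeting every $\cL_i$. In particular, $X$ is ordinary if all the forms in $\cL$ are linear.
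\end{lemma}

\begin{proof}
We use induction on $|\cL|-r$, the case $|\cL|=r$ being trivial. Suppose that $|\cL_1|\geq2$, and split $\cL_1$ into two non-empty lists with products $a$ and $b$. Put $X'=Z(a,f_2,\dots,f_r)$ and $X''=Z(b,f_2,\dots,f_r)$. By general position, $a,b$ is locally a regular sequence modulo $f_2,\dots,f_r$ along $X'\cap X''$, so
\[
0\to\cO_X\to\cO_{X'}\oplus\cO_{X''}\to\cO_{X'\cap X''}\to0
\]
is exact. The long exact sequence commutes with $F$. Taking the part on which $F$ is nilpotent is an exact operation, and for a complete intersection this part vanishes below the top degree. Hence $\df(X)=\df(X')+\df(X'')+\df(X'\cap X'')$, and the inductive hypothesis applies to all three terms.
\end{proof}

We shall quote the following results.

\begin{lemma}\label{lem:quoted}
\begin{itemize}
\item[(i)] {\rm(Igusa \cite{Ig}; see \cite[Theorem 4.3]{Ka}.)} Let $\cE$ be the universal deformation over $k[[t]]$ of a supersingular elliptic curve. The absolute Galois group of $k((t))$ acts through the whole of $\Lambda^\times$ on the generic fibre of the kernel of the iterated Verschiebung $\Ver^s\colon\cE^{(p^s)}\to\cE$.
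\item[(ii)] {\rm(McLaughlin \cite{M1,M2}.)} Let $W$ be an $\FF_p$-space of finite dimension at least $2$. An irreducible subgroup of $\SL(W)$ generated by transvections either equals $\SL(W)$ or preserves a non-degenerate alternating form.
\item[(iii)] {\rm(See \cite{Bell}.)} If $W$ is an $\FF_2$-space of finite dimension at least $4$, then $H^1(\SL(W),W)=H^1(\SL(W),W^*)=0$.
\end{itemize}
\end{lemma}

\section{Unions of linear spaces}\label{sec:base}

Let $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_r$ with $|\Omega_i|=d_i$. Choose linear forms $\ell_j$, for $j\in\Omega$, in general position on $\PP^n$, and put
\[
f^0_i=\prod_{j\in\Omega_i}\ell_j,\qquad X_0=Z(f^0_1,\dots,f^0_r).
\]
By Lemma~\ref{lem:defect}, $f^0$ lies in the open set $U'\supseteq U$ of tuples defining ordinary, possibly singular, complete intersections. Our local system extends to $U'$ by Lemma~\ref{lem:sheaf}. As $U'$ is smooth and irreducible, $\pi_1(U_k)\to\pi_1(U'_k)$ is surjective. We may therefore take $H=H^m(X_0,\ZZ_p)$, and regard $G$ as the image of $\pi_1(U'_k,f^0)$.

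A \emph{face} is a subset $S\subseteq\Omega$ which meets every part $\Omega_i$, and its \emph{dimension} is $|S|-r$. These sets index the faces of the convex polytope $\Delta$ which is the product of the simplices with vertex sets $\Omega_1,\dots,\Omega_r$. We have $\dim\Delta=D-r\geq m+1$. The linear space $P_S=Z(\ell_j:j\in S)$ has dimension $m-\dim S$, and is empty if $\dim S>m$. We write $X_S\subseteq X_0$ for the complete intersection of dimension $m$ obtained by keeping only the factors $\ell_j$ with $j\in S$.

Let $(C^\bullet(\Delta,\Lambda),\delta)$ be the cellular cochain complex of $\Delta$, and let $[S]$ be the cochain dual to an oriented face $S$. For an oriented $(m+1)$-face $T$ and an $m$-cochain $x$, write $\delta_T(x)$ for the value of $\delta x$ on $T$. In the next lemma we also allow parts of size $1$, so that part (ii) can be iterated.

\begin{lemma}\label{lem:base}
\begin{itemize}
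\item[(i)] We have $H^m(X_0,\Lambda)=C^m(\Delta,\Lambda)/\delta C^{m-1}(\Delta,\Lambda)$, and likewise over $\ZZ_p$. For an $(m+1)$-face $T$, the restriction map to $H^m(X_T,\Lambda)\cong\Lambda$ is $\delta_T$. The maps $\delta_T$ have zero common kernel.
\item[(ii)] Let $m\geq2$ and $j\in\Omega_i$, where $|\Omega_i|\geq2$. Put $\Omega'=\Omega\setminus\{j\}$ and $\Omega''=(\Omega\setminus\Omega_i)\cup\{j\}$. Then $X_0=X_{\Omega'}\cup X_{\Omega''}$, and $X_{\Omega'}\cap X_{\Omega''}$ is the union of linear spaces attached to $\Omega'$ in the hyperplane $Z(\ell_j)$. The Mayer--Vietoris map
\[
H^{m-1}(X_{\Omega'}\cap X_{\Omega''},\Lambda)\to H^m(X_0,\Lambda)
\]
sends each class $[S]$ to a unit multiple of $[S\cup\{j\}]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $K(\Omega)$ be the complex of sheaves with $\bigoplus_{\dim S=a}\Lambda_{P_S}$ in degree $a$, whose differentials are restrictions multiplied by the incidence numbers of $\Delta$. Its stalk at $x\in X_0$ is the cochain complex of the face $\{j\mid\ell_j(x)=0\}$, which is contractible. So $K(\Omega)$ resolves $\Lambda_{X_0}$. By the Artin--Schreier sequence, a projective space over $k$ has no higher cohomology with coefficients in $\Lambda$. Hence the cohomology of $X_0$ is computed by the global sections of $K(\Omega)$, which form the cochain complex of the $m$-skeleton of $\Delta$.

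This description is compatible with restriction to $X_T$ and with change of $s$. The last assertion holds because $H^m(\Delta,\Lambda)=0$.

(ii) The map $K(\Omega)\to K(\Omega')\oplus K(\Omega'')$ is surjective. Its kernel consists of the terms indexed by the sets $S\cup\{j\}$, for faces $S\subseteq\Omega'$. With suitable orientations, it is the resolution of the constant sheaf on $X_{\Omega'}\cap X_{\Omega''}$, shifted by one degree. Taking cohomology sheaves gives
\[
0\to\Lambda_{X_0}\to\Lambda_{X_{\Omega'}}\oplus\Lambda_{X_{\Omega''}}\to\Lambda_{X_{\Omega'}\cap X_{\Omega''}}\to0.
\]
This is the Mayer--Vietoris sequence, up to an automorphism of the last term. Since the intersection is connected, that automorphism is multiplication by a unit. So, up to a unit, the Mayer--Vietoris map is induced by the inclusion of the kernel in $K(\Omega)$.
\end{proof}

Two $m$-faces $S_1,S_2$ are \emph{adjacent} if $S_1\cap S_2$ is an $(m-1)$-face. Then $T=S_1\cup S_2$ is an $(m+1)$-face. Orient $T$, and orient $S_1$ and $S_2$ as parts of its boundary. The \emph{face transvection} attached to $S_1,S_2$ is the element of $\SL(H)$ given by
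\begin{equation}\label{eq:trans}
x\mapsto x+\delta_T(x)\,w,\qquad\mbox{where } w=[S_1]-[S_2].
\end{equation}
Note that $\delta_T(w)=0$. We call $w$ a \emph{direction} of $T$.

We end this section with the upper bound for $G$. For plane curves, the existence of an invariant form corresponds to the $2$-torsion point of \cite[Theorem 4.2]{CEZB}.

\begin{lemma}\label{lem:lambda}
In the exceptional case, $G$ fixes a non-zero linear form $\lambda\colon H\to\FF_2$.
\end{lemma}

\begin{proof}
Put $\varphi=f_1\cdots f_r$. The Koszul complex identifies $H^m(X_f,\cO)$, compatibly with families, with the space of $\eta\in H^n(\PP^n,\cO(-D))$ such that $f_i\eta=0$ for all $i$. Under this identification $F\eta=\varphi\eta^2$. We write $\eta$ in the usual basis of monomials with all exponents negative. Let
\[
h=\frac{\partial^{\,n+1}\varphi}{\partial x_0\cdots\partial x_n},
\]
and let $\lambda(\eta)$ be the coefficient of $(x_0\cdots x_n)^{-1}$ in $h\eta$.

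All exponents in $h\eta^2$ are even. So only the terms of $\varphi$ with all exponents odd contribute to $\lambda(F\eta)$, and the sum of these terms is $x_0\cdots x_nh$. Thus $\lambda(F\eta)$ is the coefficient of $(x_0\cdots x_n)^{-2}$ in $(h\eta)^2$, which is $\lambda(\eta)^2$. Hence $\lambda$ restricts to a morphism from the local system $\ker(F-1)$, with fibres $H^m(X_f,\FF_2)$, to the constant sheaf $\FF_2$.

The vectors fixed by $F$ span $H^m(X_f,\cO)$ for $f\in U'(k)$. So it remains only to find one such $f$, and one $\eta$, with $\lambda(\eta)\neq0$. Take $f$ of the form $f^0$, where the forms $\ell_j$ indexed by some $m$-face $S$ are $x_1,\dots,x_n$. Then $\eta=x_0^{n-D}(x_1\cdots x_n)^{-1}$ is killed by every $f_i$, and
\[
\lambda(\eta)=(D-n)\prod_{j\notin S}\ell_j(1,0,\dots,0)\neq0,
\]
because $D-n$ is odd.
\end{proof}

\section{Inertia at a supersingular elliptic curve}\label{sec:inertia}

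Let $\cE$ be as in Lemma~\ref{lem:quoted}(i). Let $\Sigma$ be a finite set, let $M$ be a direct summand of $\ZZ^\Sigma$, and consider the abelian scheme $\cA=M\otimes\cE\subseteq\cE^\Sigma$ over $k[[t]]$. Let $L$ be the function field of $\cA$, and let $I$ be an inertia subgroup of the absolute Galois group of $L$ at the prime divisor $t=0$.

The coordinates of the generic point of $\cA$ are points $z_a\in\cE(L)$, for $a\in\Sigma$. We assume that they are distinct, and identify $\Sigma$ with the set of these points. The curve $\cE_{\bar L}$ is ordinary, so there is an exact sequence
\[
\Lambda^\Sigma\xrightarrow{\ \partial\ }H^1_c(\cE_{\bar L}\setminus\Sigma,\Lambda)\xrightarrow{\ \rho\ }H^1(\cE_{\bar L},\Lambda)\cong\Lambda\to0 .
\]

\begin{lemma}\label{lem:inertia}
The group $I$ acts on $H^1(\cE_{\bar L},\Lambda)$ through the whole of $\Lambda^\times$. For every $c\in M$, some element of $I$ acts on $H^1_c(\cE_{\bar L}\setminus\Sigma,\Lambda)$ as $y\mapsto y+\rho(y)\,\partial c$.
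\end{lemma}

\begin{proof}
Let $K_s$ be the extension of $k((t))$ generated by the kernel of $\Ver^s$, let $O_s$ be its ring of integers, and identify this kernel with $\Lambda$ over $K_s$. Consider the finite morphism
\[
\cA^{(p^s)}\otimes_{k[[t]]}O_s\to\cA
\]
induced by $\Ver^s$. Its source is smooth over $O_s$ with geometrically connected fibres, so is normal and integral. Its function field $L_s$ is generated over $LK_s$ by points $\tilde z_a$ with $\Ver^s(\tilde z_a)=z_a$. The extension $L_s/L$ is Galois. By Lemma~\ref{lem:quoted}(i) its group is $(M\otimes\Lambda)\rtimes\Lambda^\times$, where $c\in M\otimes\Lambda$ fixes $K_s$ and sends $\tilde z_a$ to $\tilde z_a+c_a$.

The Verschiebung of a supersingular curve is purely inseparable, and $O_s$ has residue field $k$. So there is just one prime divisor above $t=0$, and its residue field extension is purely inseparable. Therefore $I$ maps onto ${\rm Gal}(L_s/L)$.

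Over $\bar L$, the isogeny $\Ver^s$ is a connected $\Lambda$-torsor, so its class generates $H^1(\cE_{\bar L},\Lambda)$. This gives the first assertion. Since $M\otimes\Lambda$ is stable under units, for the second we may identify this generator with $1\in\Lambda$. The group $H^1_c(\cE_{\bar L}\setminus\Sigma,\Lambda)$ classifies $\Lambda$-torsors on $\cE_{\bar L}$ together with a trivialisation over $\Sigma$. The torsor $\Ver^s$, trivialised by the points $\tilde z_a$, gives a class $y_1$ with $\rho(y_1)=1$. The element $c$ fixes the torsor and shifts the trivialisation by $c$. Thus it sends $y_1$ to $y_1\pm\partial c$, with a sign independent of $c$. It fixes the image of $\partial$ pointwise, because the points $z_a$ are defined over $L$. The second assertion follows.
\end{proof}

\section{Transvections in the monodromy group}\label{sec:trans}

Fix adjacent $m$-faces $S_1=S\cup\{j_1\}$ and $S_2=S\cup\{j_2\}$, and put $T=S\cup\{j_1,j_2\}$. Choose a vertex (a $0$-face) $v\subseteq S$. Let $Q$ consist of $j_1$, $j_2$ and the elements of $v$ which lie in the same part as $j_1$ or $j_2$. Then $e:=|Q|$ is $3$ if $j_1,j_2$ lie in the same part, and is $4$ otherwise. Put
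\[
R=S\setminus v,\qquad A=T\setminus Q,\qquad J=\Omega\setminus T,\qquad \Pi=Z(\ell_j:j\in A).
\]
Thus $|R|=m-1$, $R\subseteq A$ and $\Pi\cong\PP^{e-1}$.

\subsection{A family containing an elliptic curve}

We deform $f^0$ as follows. If $e=3$, we replace the product of the three factors indexed by $Q$ by an arbitrary cubic form $g$. If $e=4$, then $Q$ indexes two factors in each of two equations, and we replace these two products by an arbitrary pair $g$ of quadratic forms. We let the $\ell_j$ with $j\in J$ be arbitrary linear forms, and we keep the $\ell_j$ with $j\in A$ fixed. Let $B$ be the affine space of these parameters, and let $\beta_0\in B$ be the point giving $f^0$. Each point of $B$ defines the following schemes:
\begin{itemize}
\item $X$, given by the deformed equations;
\item $Y\subseteq X$, obtained by deleting the factors $\ell_j$ with $j\in J$;
\item $C\subseteq X$, obtained by deleting the factors $\ell_j$ with $j\in R$, and then imposing the equations $\ell_j=0$ for $j\in R$;
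\item $E=Z(g)\cap\Pi$, which is obtained from $Y$ as $C$ is from $X$;
\item $\Sigma_j=E\cap Z(\ell_j)$ for $j\in J$, and $\Sigma=\bigcup_{j\in J}\Sigma_j$.
\end{itemize}
Note that $E\setminus\Sigma$ is the open subset of $C$ on which no $\ell_j$ with $j\in J$ vanishes. At $\beta_0$ we have $X=X_0$ and $Y=X_T$, and $E$ is a polygon of $e$ lines.

Let $\cL$ be the list consisting of the form or forms in $g$, together with the $\ell_j$ for $j\in A\cup J$. Let $B^+\subseteq B$ be the open set on which $\cL$ is in general position and $Z(\cL')$ is ordinary for every sublist $\cL'$, except possibly the sublist $(g,\ell_j:j\in A)$ which defines $E$. Over $B^+$, the $\Sigma_j$ are disjoint and finite \'etale of degree $e$, and Lemma~\ref{lem:defect} gives
\begin{equation}\label{eq:def}
\df(X)=\df(E)=\df(Y).
\end{equation}
Let $B^\circ\subseteq B^+$ be the open set on which $E$ is ordinary too. It is irreducible, it contains $\beta_0$ by Lemma~\ref{lem:defect}, and it maps to $U'$ by \eqref{eq:def}.

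\begin{lemma}\label{lem:point}
There is a point $\beta\in B^+(k)$ at which $E$ is a smooth supersingular curve of genus $1$.
\end{lemma}

\begin{proof}
Embed a supersingular elliptic curve $E$ in $\Pi$ by a complete linear system of degree $e$. It is defined by a cubic form, or a pair of quadratic forms, $\bar g$ on $\Pi$.

For $a\in A$, let $\Pi_a=Z(\ell_j:j\in A\setminus\{a\})\cong\PP^e$. We first extend $\bar g$ to $\Pi_a$ so that the surface it defines has an ordinary hyperplane section. Choose a hyperplane $\Pi'\neq\Pi$ of $\Pi_a$ which meets $E$ in $e$ distinct points. If $e=3$, the restriction of $\bar g$ to $\Pi\cap\Pi'$ is a product of three linear forms. If $e=4$, no three of the four points are collinear. Then, after a linear change of the two equations, each restricts to a product of two linear forms. In both cases these $e$ linear forms span the linear forms on $\Pi\cap\Pi'$, so they can be extended to a basis of the linear forms on $\Pi'$. The corresponding products define a polygon in $\Pi'$, which is ordinary by Lemma~\ref{lem:defect}. Undoing the linear change, we obtain equations for the polygon which agree with $\bar g$ on $\Pi\cap\Pi'$. These equations and $\bar g$ have a common extension to $\Pi_a$, as required.

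Taking the $\ell_a$ with $a\in A$ among the coordinates, we see that the extensions to the various $\Pi_a$ are restrictions of a single $g$ on $\PP^n$. Fix this $g$. We claim that a general choice of the $\ell_j$, for $j\in J$, gives a point of $B^+$.

The list $(g,\ell_j:j\in A)$ is a regular sequence, since it defines the curve $E$. So $\cL$ is in general position for general $\ell_j$. Each remaining condition is open, so we may treat one sublist $\cL'$ at a time. Write $Z(\cL')=Z'\cap Z(\ell_j:j\in J')$, where $J'\subseteq J$ and $Z'$ is defined by some of the equations of $E$. Inside a linear space, $Z(\cL')$ is defined by at most one cubic or at most two quadrics. Hence its top coherent cohomology vanishes, unless it is finite or is a curve whose equations include all of $g$.

Suppose that $Z(\cL')$ is finite. Every component of $Z'$ meets $E$, and $Z'$ is smooth along $E$ because $E$ is a smooth complete intersection. So $Z'$ is generically smooth, and its general finite linear section is reduced.

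Suppose that $Z(\cL')$ is such a curve, and that $\cL'$ is not the list defining $E$. Then $Z'$ is obtained by omitting $|J'|\geq1$ of the linear equations of $E$. Let $\ell_a$ be one of these. Specialise the forms indexed by $J'$ to the other omitted equations, together with a form cutting out $\Pi'$ in $\Pi_a$. Then $Z(\cL')$ becomes the ordinary polygon constructed above, so it is also ordinary for a general choice.
\end{proof}

\subsection{The action of inertia}

\begin{lemma}\label{lem:key}
The group $G$ contains every face transvection, and $\det G=\ZZ_p^\times$.
\end{lemma}

\begin{proof}
As $G$ is compact, it is enough to prove both assertions modulo $p^s$ for each $s$. We consider the face transvection attached to $S_1,S_2$, and omit the coefficients $\Lambda$ from the notation.

\medskip\noindent\emph{Step 1: the local systems.}
We pass from $X$ to $C$, and from $Y$ to $E$, in $m-1$ steps, one for each $j\in R$. At each step we split off the factor $\ell_j$ from one equation, which expresses the scheme as a union of two closed subschemes, and we take their intersection. The Mayer--Vietoris maps for these unions give a commutative diagram of sheaves on $B^+$, with fibres
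\[
\begin{array}{ccccccc}
\Lambda^\Sigma&\xrightarrow{\ \partial\ }&H^1_c(E\setminus\Sigma)&\longrightarrow&H^1(C)&\longrightarrow&H^m(X)\\[2pt]
&&&&\downarrow&&\downarrow\\[2pt]
&&&&H^1(E)&\longrightarrow&H^m(Y).
\end{array}
\]
Write $\iota\colon H^1_c(E\setminus\Sigma)\to H^m(X)$ and $\rho\colon H^1_c(E\setminus\Sigma)\to H^1(E)$ for the composites, and let $\cN$ be the kernel of $H^m(X)\to H^m(Y)$. By \eqref{eq:def} and Lemma~\ref{lem:sheaf}(ii), $\cN$ is a local system on the whole of $B^+$.

Over $B^\circ$, the bottom arrow is a map of local systems of rank one. At $\beta_0$ it sends $[v\cup\{j_1\}]$ to a unit multiple of the generator $[S_1]$, by Lemma~\ref{lem:base}. So it is an isomorphism over $B^\circ$. Since $\rho$ is surjective and $\rho\partial=0$, over $B^\circ$ we have
\begin{equation}\label{eq:sum}
H^m(X)=\cN+{\rm im}\,\iota,\qquad {\rm im}(\iota\partial)\subseteq\cN .
\end{equation}
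Let $\cM\subseteq\Lambda^\Sigma$ be the local system of functions whose sum over $\Sigma_j$ is the same for all $j\in J$.

\medskip\noindent\emph{Step 2: deforming the supersingular curve.}
Take $\beta$ as in Lemma~\ref{lem:point}, choose an origin on its curve $E$, and let $\cE$ be the universal deformation of $E$. Using the set $\Sigma$ at $\beta$, let $M\subseteq\ZZ^\Sigma$ be the direct summand of functions with equal sums over all the $\Sigma_j$. Then $\cA=M\otimes\cE$ parametrises the tuples $(z_a)_{a\in\Sigma}$ for which $\sum_{a\in\Sigma_j}z_a$ is independent of $j$. The hyperplane sections $\Sigma_j$ of $E$ are linearly equivalent, so they define a closed point of the special fibre of $\cA$. Let $O$ be the local ring of $\cA$ at this point.

We lift $\beta$ to a point of $B(O)$. By Abel's theorem, the tautological divisors $\sum_{a\in\Sigma_j}(z_a)$ on $\cE_O$ all define the same line bundle $\mathcal F$, which lifts $\cO_E(1)$. (If $J$ is empty, let $\mathcal F$ be any lift.) The modules $H^0(\mathcal F^{\otimes i})$, for $i\geq1$, are free and compatible with reduction. So we may lift the coordinates of $\Pi$ to a basis of $H^0(\mathcal F)$, which embeds $\cE_O$ in $\Pi_O$. By Nakayama's lemma the maps ${\rm Sym}^iH^0(\mathcal F)\to H^0(\mathcal F^{\otimes i})$ are surjective, so $g|_\Pi$ lifts to equations for $\cE_O$. Each $\ell_j|_\Pi$, for $j\in J$, lifts to a linear form cutting out the $j$th tautological divisor. We keep the remaining coefficients of $g$ and the $\ell_j$ constant.

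The resulting morphism ${\rm Spec}\,O\to B$ sends the closed point to $\beta$, so its image lies in $B^+$. It sends the generic point ${\rm Spec}\,L$ into $B^\circ$, and there the pair $(E,\Sigma)$ is the pair considered in Section~\ref{sec:inertia}. The generic point of the divisor $t=0$ lies in ${\rm Spec}\,O$, and $\cN$ is a local system on $B^+$. Hence the inertia group $I$ acts trivially on $\cN_{\bar L}$.

By Lemma~\ref{lem:inertia}, $I$ acts on $H^m(X_{\bar L})/\cN_{\bar L}\cong H^1(E_{\bar L})$ through all of $\Lambda^\times$. This proves the assertion about determinants. By the same lemma and \eqref{eq:sum}, for each $c\in\cM_{\bar L}$ some element of $I$ acts on $H^m(X_{\bar L})$ as $x\mapsto x+\bar x\,\iota\partial c$, where $\bar x$ is the image of $x$ in $H^m(Y_{\bar L})\cong\Lambda$. Now transport these elements to $\beta_0$ along an \'etale path in $B^\circ$. We conclude that the reduction of $G$ modulo $p^s$ contains the map
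\begin{equation}\label{eq:found}
x\mapsto x+\delta_T(x)\,\iota\partial c
\end{equation}
for every $c\in\cM_{\beta_0}$.

\medskip\noindent\emph{Step 3: the computation at $\beta_0$.}
Here $C$ is a nodal union of lines, whose dual graph is the $1$-skeleton of the face $\Omega\setminus R$. The line $P_{R\cup v}$, corresponding to the vertex $v$, lies in $E$ and contains exactly one point of each $\Sigma_j$. So the characteristic function $c$ of $\Sigma\cap P_{R\cup v}$ belongs to $\cM_{\beta_0}$.

The image of $\partial c$ in $H^1(C)$ is obtained from the trivial torsor by shifting the gluing by $1$ at these points. Up to sign it is $\sum_{j\in J}[v\cup\{j\}]$, where all edges are oriented away from $v$. The only other edges at $v$ are $v\cup\{j_1\}$ and $v\cup\{j_2\}$, and the sum of all the edges at $v$ is a coboundary. Hence this image is $\pm([v\cup\{j_1\}]+[v\cup\{j_2\}])$.

By Lemma~\ref{lem:base}(ii), $\iota\partial c=u_1[S_1]+u_2[S_2]$ for some units $u_1,u_2$, where $S_1,S_2$ are oriented as in \eqref{eq:trans}. By \eqref{eq:sum} this class is killed by $\delta_T$, so $u_2=-u_1$. Applying \eqref{eq:found} to $u_1^{-1}c$ gives the required face transvection.
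\end{proof}

\section{The group generated by the face transvections}\label{sec:gen}

In this section we assume that $D\geq n+2$. Let $G_1\leq G\cap\SL(H)$ be the closed subgroup generated by the face transvections, and let $H'\leq H$ be the $\ZZ_p$-span of all the directions. Put $\bar H=H/pH$, and let $\bar G_1$ and $W$ be the images of $G_1$ and $H'$ modulo $p$. We use the standard fact that, for $1\leq a\leq\dim P$, any two $a$-faces of a convex polytope $P$ are joined by a chain of $a$-faces in which consecutive members share an $(a-1)$-face.

\begin{lemma}\label{lem:directions}
Outside the exceptional case, $H'=H$. In the exceptional case, $H'=\ker\lambda$.
\end{lemma}

\begin{proof}
Let $S$ be an $(m-1)$-face. It lies in the $m$-faces $S\cup\{j\}$, for $j\notin S$, and there are $D-n+1\geq3$ of these. Orient them so that $\delta[S]=\sum_j[S\cup\{j\}]$, and let $y_j\in H$ be their classes. Then $\sum_jy_j=0$.

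For distinct $j,j'\notin S$ and $T=S\cup\{j,j'\}$, the identity $\delta^2=0$ gives $\delta_T(y_j)=-\delta_T(y_{j'})$. So $y_j+y_{j'}$ is, up to sign, a direction of $T$. As there are at least three indices, the $y_j$ are all equal modulo $H'$. Their common value is killed by $2$ and by $D-n+1$.

Using chains of adjacent $m$-faces, we see that $H/H'$ is cyclic and is killed by $2$ and by $D-n+1$. So it vanishes outside the exceptional case, and has order at most $2$ in that case. Finally, $\lambda$ is fixed by each map \eqref{eq:trans} and $\delta_T$ is surjective, so $\lambda$ vanishes on $H'$.
\end{proof}

In the exceptional case we have $D\geq n+3$. The Hilbert function of $k[x_0,\dots,x_n]/(f)$ is non-decreasing, so $N\geq\binom{n+2}{2}-r\geq5$. Thus $\dim W=N-1\geq4$, and Lemma~\ref{lem:quoted}(iii) applies to $W$.

\begin{lemma}\label{lem:modp}
Outside the exceptional case, $\bar G_1=\SL(\bar H)$. In the exceptional case, $\bar G_1$ is the stabiliser of $\lambda$ in $\SL(\bar H)$.
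\end{lemma}

\begin{proof}
Let $T$ be an $(m+1)$-face, with its facets oriented as parts of its boundary. Since $D\geq n+2$, there exists $j\notin T$. For each facet $S$ of $T$, the $(m+1)$-face $S\cup\{j\}$ contains no other facet of $T$. Applying the maps $\delta_{S\cup\{j\}}$, we see that the classes of the facets of $T$ are linearly independent in $\bar H$. The directions of $T$ span the subspace $W_T$ generated by the differences of these classes. As $T$ has at least three facets, $\dim W_T\geq2$ and $N\geq3$. Moreover, if another $(m+1)$-face $T'$ shares a facet with $T$, then it shares only one, so $\delta_{T'}$ is non-zero on $W_T$.

Let $W_0$ be a non-zero $\bar G_1$-submodule of $\bar H$. By Lemma~\ref{lem:base}(i), some $\delta_T$ is non-zero on $W_0$, and then $W_T\subseteq W_0$ by \eqref{eq:trans}. By the previous paragraph the same holds for each $T'$ sharing a facet with $T$, and hence for every $(m+1)$-face. Thus
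\begin{equation}\label{eq:socle}
\mbox{every non-zero $\bar G_1$-submodule of $\bar H$ contains $W$.}
\end{equation}
In particular $W$ is irreducible.

Each $\delta_T$ is non-zero on $W$, so the face transvections restrict to non-trivial transvections of $W$. Two of them have the same fixed hyperplane and independent directions, since $\dim W_T\geq2$. This cannot happen in a symplectic group, where the fixed hyperplane of a transvection is the orthogonal complement of its direction. By Lemma~\ref{lem:quoted}(ii), $\bar G_1$ induces $\SL(W)$ on $W$. Outside the exceptional case $W=\bar H$, and we are done.

In the exceptional case, the stabiliser of $\lambda$ is the affine group $W\rtimes\SL(W)$ of the affine hyperplane $\lambda=1$. Its translations are the maps $x\mapsto x+\lambda(x)u$ with $u\in W$. The translations in $\bar G_1$ form an $\SL(W)$-submodule of $W$, so we need only show that this submodule is non-zero. If it were zero, then $\bar G_1\cong\SL(W)$ would fix a point of the affine hyperplane, because $H^1(\SL(W),W)=0$. This contradicts \eqref{eq:socle}.
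\end{proof}

We lift this result through the congruence filtration, in the manner of Serre \cite[Chapter IV]{Se}. The exceptional case needs an extra argument modulo $4$.

\begin{lemma}\label{lem:lift}
The group $G_1$ contains the kernel of $\SL(H)\to\SL(\bar H)$.
\end{lemma}

\begin{proof}
Let $\mathfrak{sl}$ be the space of endomorphisms of $\bar H$ of trace zero. For $i\geq1$, let $\mathfrak g_i$ be the set of $\xi\in\mathfrak{sl}$ such that some element of $G_1$ is congruent to $1+p^i\xi$ modulo $p^{i+1}$. This is a subspace invariant under conjugation by $\bar G_1$. As $G_1$ is closed, it suffices to prove that $\mathfrak g_i=\mathfrak{sl}$ for all $i$.

Write $u\otimes\psi$ for the map $x\mapsto\psi(x)u$. The $p^i$th power of \eqref{eq:trans} is $1+p^i\,w\otimes\delta_T$, so $\mathfrak g_i$ contains the reduction of $w\otimes\delta_T$, which is nilpotent of rank one. The nilpotent maps of rank one span $\mathfrak{sl}$, and are all conjugate under $\SL(\bar H)$ since $N\geq3$. By Lemma~\ref{lem:modp}, this settles everything but the exceptional case, which we now assume.

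By Lemma~\ref{lem:modp}, the $\bar G_1$-conjugates of $w\otimes\delta_T$ are all the maps $u\otimes\psi$ with $0\neq u\in W$, $\psi(u)=0$ and $\psi|_W\neq0$. Their span contains each $u\otimes\lambda$ with $u\in W$, and restricts onto the endomorphisms of $W$ of trace zero. So $\mathfrak g_1$ contains the kernel of the equivariant map
\[
\theta\colon\mathfrak{sl}\to\bar H^*,\qquad \xi\mapsto\lambda\circ\xi .
\]
The only $\bar G_1$-submodules of $\bar H^*$ are $0$, $\la\lambda\ra$ and $\bar H^*$. Hence either $\mathfrak g_1=\mathfrak{sl}$ or $\theta(\mathfrak g_1)\subseteq\la\lambda\ra$.

Suppose that the second alternative holds. Let $\mathcal S$ be the set of homomorphisms $\nu\colon H\to\ZZ/4$ lifting $\lambda$, taken up to sign. Since $-\nu=\nu+2\lambda$, this is an affine space over $\bar H^*/\la\lambda\ra=W^*$. Our supposition says that $G_1$ acts on $\mathcal S$ through $\bar G_1=W\rtimes\SL(W)$. The subgroup $W$ acts trivially on $W^*$, so it acts on $\mathcal S$ by translations, through an $\SL(W)$-homomorphism $W\to W^*$. This homomorphism is zero, as $W$ and $W^*$ are non-isomorphic irreducible modules. So the action factors through $\SL(W)$. It has a fixed point $\pm\nu$, because $H^1(\SL(W),W^*)=0$.

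Composition with the map \eqref{eq:trans} changes $\nu$ to $\nu+\nu(w)\delta_T$. Therefore $\nu(w)\delta_T\in\{0,2\lambda\}$. Evaluating at an element of $H'=\ker\lambda$ on which $\delta_T$ is a unit, we obtain $\nu(w)=0$. Thus the surjection $\nu\colon H\to\ZZ/4$ vanishes on $H'$. This is impossible, as $H'$ has index $2$ by Lemma~\ref{lem:directions}.

Hence $\mathfrak g_1=\mathfrak{sl}$. If $\gamma\equiv1+2^i\xi\pmod{2^{i+1}}$ and $\xi^2=0$ on $\bar H$, then $\gamma^2\equiv1+2^{i+1}\xi\pmod{2^{i+2}}$. By induction, every $\mathfrak g_i$ contains all nilpotent maps of rank one, and so equals $\mathfrak{sl}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:short}, \ref{thm:main} and~\ref{thm:class}}\label{sec:proof}

Let $G^*$ be $\GL(H)$ outside the exceptional case, and the stabiliser of $\lambda$ in that case. Then $G\leq G^*$ by Lemma~\ref{lem:lambda}, and $\det G=\ZZ_p^\times$ by Lemma~\ref{lem:key}. Also $G$ contains $G^*\cap\SL(H)$. This is trivial if $D=n+1$, since then $N=1$, and it follows from Lemmas~\ref{lem:modp} and~\ref{lem:lift} if $D\geq n+2$. Hence $G=G^*$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:short}.

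For Theorem~\ref{thm:class}, note that $U$ and the local system are defined over $\FF_p$, and that the arithmetic monodromy group normalises $G$. Now $G$ is its own normaliser in $\GL(H)$, because in the exceptional case $\lambda$ is the only non-zero form modulo $2$ which $G$ fixes. So the arithmetic monodromy group is $G$ as well. By the Chebotarev density theorem \cite[Theorem 9.7.13]{KS}, the Frobenius classes of the points of $U(\FF_q)$ are equidistributed in each finite quotient of $G$, with error $O(q^{-1/2})$. The tuples outside $U$ form a proportion $O(q^{-1})$ of all tuples over $\FF_q$, and may be ignored.

Let $m=1$. The \'etale $p$-adic Tate module of the Jacobian of $X_f$ is $H^*={\rm Hom}(H,\ZZ_p)$. If Frobenius acts on it as $\gamma$, then the $p$-part of ${\rm Pic}^0(X_f)(\FF_q)$ is isomorphic to ${\rm coker}(\gamma-1)$. Whether this cokernel is isomorphic to $\Gamma$ depends only on $\gamma$ modulo $p^s$, for any $s$ with $p^{s-1}\Gamma=0$. So, up to $O(q^{-1/2})$, the required probability is the probability $\kappa$ that ${\rm coker}(\gamma-1)\cong\Gamma$ for a Haar random element $\gamma$ of $G$ acting on $H^*$.

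Outside the exceptional case, $\kappa=\mu_N(\Gamma)$. In the exceptional case, $G$ is the stabiliser in $\GL(H^*)$ of the non-zero vector $\lambda\in H^*/2H^*$. For each of the $2^N-1$ non-zero vectors of $H^*/2H^*$, the elements $\gamma\in\GL(H^*)$ which fix that vector and satisfy ${\rm coker}(\gamma-1)\cong\Gamma$ therefore form a set of measure $\kappa/(2^N-1)$. On the other hand, each $\gamma$ with this cokernel fixes exactly $|\Gamma/2\Gamma|-1$ non-zero vectors modulo $2$. Summing over the vectors gives $\kappa=(|\Gamma/2\Gamma|-1)\,\mu_N(\Gamma)$, which completes the proof of Theorem~\ref{thm:class}.

\end{document}
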